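# Efficient Likelihood Estimation of Ordinal Time Series with Long Memory

Claude

*Autonomous unpublished manuscript*

## Abstract

We establish the limit theory of the exact likelihood for binary and ordinal time series with a long memory Gaussian copula. Standard moment estimators for these series can converge slowly, and to non-Gaussian limits, once the memory parameter $d$ exceeds $1/4$. We show that the likelihood has no such breakdown. For every $0<d<1/2$, and with the margin unknown, the model is locally asymptotically normal, the maximum likelihood estimator is efficient, and the posterior satisfies a Bernstein–von Mises theorem. All dependence parameters are estimated at rate $\sqrt n$. Exactly one direction of the margin has the slower rate $n^{1/2-d}$, and in that direction discretization loses no information asymptotically. The proof rests on a variational formula for the missing information in an augmented likelihood. In particular, the Hurst index of fractional Gaussian noise is estimated efficiently from its signs for all $1/2<H<1$.

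## 1 Introduction

The likelihood of $n$ observations on an ordinal time series with a Gaussian copula is an $n$-dimensional normal box probability. The model goes back to work on clipped Gaussian processes (Kedem, 1980). It is now fitted by simulated likelihood (Masarotto and Varin, 2012; Jia et al., 2023), and Bayesian data augmentation is also available (Pitt, Chan and Kohn, 2006). One attraction of a latent Gaussian series is that it allows discrete data to have long memory (Livsey et al., 2018). However, to our knowledge the rate, limit distribution and efficiency of the maximum likelihood estimator (MLE) have remained open in this case.

Existing theory does not apply. When the Gaussian series is itself observed, Dahlhaus (1989) proves efficiency of the MLE and Cohen et al. (2013) prove local asymptotic normality, both using the explicit Gaussian density. For hidden Markov models, Bickel, Ritov and Rydén (1998) and Jensen and Petersen (1999) rely on geometric forgetting of the filter, which is unavailable here.

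Nor is it clear that the usual conclusions should hold. Averages of nonlinear functions of a long memory series often have slow rates and non-Gaussian limits (Dobrushin and Major, 1979; Taqqu, 1979; Arcones, 1994). For example, the frequency of sign changes is a classical estimator of the Hurst index $H$, but its error has order $n^{2H-2}$ when $H>3/4$; see Sinn and Keller (2011) and Betken et al. (2021). Whittle estimators applied to transformed Gaussian series can fail in the same way (Giraitis and Taqqu, 1999).

In this paper we solve the problem for any finite number of categories and the whole range of stationary long memory. We augment the data with latent variables whose posterior is log-concave. The main step is to show that the posterior law of the augmented score, once centered and scaled, is asymptotically normal with a *nonrandom* variance. We obtain this variance from a variational problem, so no estimate of the decay of posterior correlations is needed.

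The finite-dimensional variance formula we use is that of Helffer and Sjöstrand (1994), and its use in central limit theorems is due to Naddaf and Spencer (1997). The passage from complete to incomplete data follows Le Cam and Yang (1988), and the passage to estimators follows Ibragimov and Has'minskii (1981). The new difficulty is degeneracy. The latent precision vanishes at frequency zero, while the curvature supplied by an observation vanishes when the latent value is extreme. The posterior is therefore not uniformly log-concave as $n$ grows.

Section 2 specifies the model. Section 3 gives the augmentation, the main results and three examples, and Section 4 discusses their scope. All proofs are in the appendices.

## 2 Copula Model

### 2.1 Ordinal Margins

Let $\{X_t\}$ be a stationary Gaussian series with mean zero, variance one and autocorrelations
$$\gamma_\beta(k)=\frac1{2\pi}\int_{-\pi}^{\pi}e^{ik\lambda}f_\beta(\lambda)\,d\lambda .$$
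For $K\ge1$ and cut points $-\infty=c_0<c_1=0<c_2<\dots<c_{K+1}=\infty$, set
$$Y_t=k\quad\text{if}\quad c_k<\mu+X_t\le c_{k+1},\qquad k=0,\dots,K .$$
Then $P(Y_t\ge k)=\Phi(\mu-c_k)$, where $\Phi$ and $\phi$ denote the standard normal distribution function and density. Every positive mass function on $\{0,\dots,K\}$ has this form.

We call $\mu$ the level, collect the finite widths $c_{k+1}-c_k$ in a vector $\omega$, and write $\theta=(\beta,\omega)$ and $\psi=(\mu,\theta)$. The parameter space $\Psi$ is a compact rectangle on which the widths are positive, and the true value $\psi_0$ is interior. The likelihood of $\mathbf Y=(Y_1,\dots,Y_n)$ is denoted $L_n(\psi)$.

### 2.2 Long Memory

We assume the following throughout, with constants uniform on $\Psi$.

- **(A1)** $f_\beta(\lambda)=|1-e^{i\lambda}|^{-2d(\beta)}g_\beta(\lambda)$, where $d$ is Lipschitz with values in $(0,1/2)$, and $g$ is positive, even in $\lambda$ and jointly continuous.
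- **(A2)** For $\lambda\neq0$, $f_\beta(\lambda)$ is continuously differentiable in $\beta$, with $|\nabla_\beta\log f_\beta(\lambda)|\le C(1+|\log|\lambda||)$.
- **(A3)** $|\gamma_\beta(k)|\le C(1+|k|)^{2d(\beta)-1}$ and $\sum_k|\gamma_\beta(k+1)-\gamma_\beta(k)|\le C$.
- **(A4)** The map $\beta\mapsto f_\beta$ is injective, and the components of $\nabla_\beta f_{\beta_0}$ are linearly independent in $L^1$.

These conditions hold for fractional Gaussian noise with $H=d+1/2$. They also hold for identifiable, causal and invertible ARFIMA$(p,d,q)$ families scaled to unit variance. We write $d_0=d(\beta_0)$ and $\bar d=\max d<1/2$.

Let $\Gamma_n$ be the true covariance matrix of $(X_1,\dots,X_n)$, and let
$$r_n^2=\mathbf 1'\Gamma_n^{-1}\mathbf 1 .$$
This would be the Fisher information for $\mu$ if the series $\mu+X_t$ were observed. Adenstedt (1974) shows that for any spectral density $|1-e^{i\lambda}|^{-2d}g(\lambda)$ with $g$ positive and continuous,
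$$\mathbf 1'\Gamma_n^{-1}\mathbf 1\sim C_d\,n^{1-2d}/g(0),\tag{1}$$
where $C_d>0$ depends only on $d$.

## 3 Likelihood-Based Estimation

### 3.1 Data Augmentation

Put $\sigma^2=\frac12\inf_{\beta,\lambda}f_\beta(\lambda)>0$ and $\tilde f_\beta=f_\beta-\sigma^2$. Let $\{z_t\}$ and $\{\epsilon_t\}$ be independent standard Gaussian white noises. Let $\xi_t(\beta)$ be the linear filter of $z$ with transfer function $\tilde f_\beta^{1/2}$. We may take $X_t=\xi_t(\beta)+\sigma\epsilon_t$. Given $z$, the observations are independent with ordinal probit mass functions $p(\cdot\mid\mu+\xi_t(\beta),\omega)$, where
$$p(k\mid x,\omega)=\Phi\{(c_{k+1}-x)/\sigma\}-\Phi\{(c_k-x)/\sigma\}.$$
Hence
$$L_n(\psi)=E_z\prod_{t=1}^n p(Y_t\mid\mu+\xi_t(\beta),\omega).\tag{2}$$
All derivatives of $p$ are bounded. Those of $\log p$ grow at most polynomially in $x$, uniformly in $\omega$. By (A2), $\xi_t(\beta)$ is continuously differentiable in $L^2$.

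From here on, quantities without a parameter are evaluated at $\psi_0$, and $\Sigma_n=\Gamma_n-\sigma^2I$. The curvature
$$\kappa_t=-\partial_x^2\log p(Y_t\mid\mu_0+\xi_t,\omega_0)$$
equals $\sigma^{-2}$ times one minus the variance of a truncated standard normal variable. It therefore lies in $(0,\sigma^{-2})$ and is continuous in $\xi_t$, but it is not bounded away from zero.

The process $\{(\xi_t,Y_t)\}$ is stationary and ergodic. For any function $w$ of it, $w_t$ denotes its translate by $t$, so that $w_0=w$. The augmented score for $\theta$ is $\sum_{t=1}^ns^*_t$, where
$$s^*=\nabla_\theta\log p(Y_0\mid\mu_0+\xi_0(\beta),\omega)\big|_{\theta=\theta_0}.$$
Because $\tilde f>0$, the series $z$ and $\xi$ have the same closed linear span. Thus $s^*$ is a function of $(\xi,Y_0)$, and $E(s^*\mid\xi)=0$. Differentiating Equation (2) gives
$$\nabla_\theta\log L_n(\psi_0)=E\Big(\sum_{t=1}^ns_t^*\,\Big|\,\mathbf Y\Big).\tag{3}$$

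### 3.2 A Variational Formula for the Missing Information

Let $\mathcal W$ be the space of functions of finitely many $(\xi_t,Y_t)$ that are smooth in $\xi$ and bounded together with all their derivatives. Write $\partial_j$ for differentiation in $\xi_j$ with the observations held fixed. For $w\in\mathcal W$, define the measure $\rho_w$ by $E(w_0w_t)=\int e^{it\lambda}\rho_w(d\lambda)$, and set
$$\mathcal E(w)=\sum_jE(\partial_jw)^2+E(\kappa_0w^2)+\int\tilde f^{-1}\,d\rho_w,\qquad Dw=\sum_t\partial_0w_t .$$
Here $\tilde f^{-1}$ is continuous and vanishes at zero.

**Theorem 1.** *Let $s$ be a real square-integrable function of $(\xi,Y_0)$ with $E(s\mid\xi)=0$. Put $S_n=\sum_{t=1}^ns_t$ and $R_n=n^{-1/2}\{S_n-E(S_n\mid\mathbf Y)\}$. Then:*

*(a) $ER_n^2$ converges to a finite limit $v(s)$. When $s\in\mathcal W$,*
$$v(s)=\sup_{w\in\mathcal W}\{2E(w\,Ds)-\mathcal E(w)\}.\tag{4}$$

*(b) For each real $x$, $E(e^{ixR_n}\mid\mathbf Y)\to e^{-v(s)x^2/2}$ in probability.*

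**Proof**: See Appendix A.

As a limit of quadratic forms, $v(a's^*)=a'Va$ for some matrix $V$. This is the missing information per observation, in the sense of Louis (1982). By Equation (3), the Fisher information per observation for $\theta$ converges to
$$\mathcal I=E(s^*s^{*\prime})-V .$$

### 3.3 Local Asymptotic Normality

For $h=(h_0,h_1)$, define
$$Z_n(h)=L_n(\mu_0+h_0/r_n,\ \theta_0+h_1/\sqrt n)\big/L_n(\psi_0).$$
Let $\alpha=\Gamma_n^{-1}\mathbf 1/r_n$ and $\mathcal J=\operatorname{diag}(1,\mathcal I)$. Let $\Delta_n=(\Delta_{n0},\Delta_{n1})$ have components
$$\Delta_{n0}=\sum_{t=1}^n\alpha_t\,\frac{1\{Y_t\ge1\}-\Phi(\mu_0)}{\phi(\mu_0)},\qquad \Delta_{n1}=n^{-1/2}\nabla_\theta\log L_n(\psi_0).$$

**Theorem 2.** *Under $\psi_0$, $\Delta_n\Rightarrow N(0,\mathcal J)$, and for every $h$,*
$$\log Z_n(h)=h'\Delta_n-\tfrac12h'\mathcal Jh+o_p(1).$$

**Proof**: See Appendix B.

Two features of $\mathcal J$ stand out. Its first entry is one, so even binary data carry asymptotically as much information on the level as the latent series does. It is also block diagonal, so ignorance of the level costs nothing when estimating $\theta$.

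### 3.4 Maximum Likelihood and Bayesian Estimators

Let $(\hat\mu,\hat\theta)$ be any global maximizer of $L_n$ on $\Psi$, and let $\hat h=(r_n(\hat\mu-\mu_0),\sqrt n(\hat\theta-\theta_0))$.

**Theorem 3.** *The matrix $\mathcal I$ is positive definite, and:*

*(a) $\hat h=\mathcal J^{-1}\Delta_n+o_p(1)$. In particular,*
$$r_n(\hat\mu-\mu_0)\Rightarrow N(0,1),\qquad\sqrt n(\hat\theta-\theta_0)\Rightarrow N(0,\mathcal I^{-1}),$$
*jointly and with independent limits.*

*(b) For any bounded prior density that is continuous and positive at $\psi_0$, the total variation distance between the posterior of $h$ and $N(\hat h,\mathcal J^{-1})$ tends to zero in probability.*

*(c) Let $\vartheta\mapsto\psi(\vartheta)\in\Psi$ be a continuous injective submodel on a compact set. Suppose it is differentiable at an interior point $\vartheta_0$ with $\psi(\vartheta_0)=\psi_0$, and that $G=\partial\theta/\partial\vartheta'$ has full column rank there. Then the submodel MLE satisfies*
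$$\sqrt n(\hat\vartheta-\vartheta_0)=(G'\mathcal IG)^{-1}G'\Delta_{n1}+o_p(1)\Rightarrow N(0,(G'\mathcal IG)^{-1}).$$

**Proof**: See Appendix C.

By Theorem 2 and Le Cam's third lemma, the estimators in (a) and (c) are regular and attain the bound in the Hájek–Le Cam convolution theorem (van der Vaart, 1998, Chapters 6–8). This is the sense in which they are efficient.

### 3.5 Examples

*Signs of fractional Gaussian noise.* Take $K=1$, fix $\mu=0$ and apply Theorem 3(c). The MLE of $H$ is asymptotically normal at rate $\sqrt n$ for every $H\in(1/2,1)$. At $H=0.9$ its error has order $n^{-1/2}$, compared with $n^{-1/5}$ for the frequency of sign changes.

*Ordinal ARFIMA series with a free margin.* Theorem 3(a) gives rate $\sqrt n$ for $d$, the ARMA coefficients and all category widths. It is known that the empirical distribution function of such a series has a slow component of rank one (Dehling and Taqqu, 1989). Under maximum likelihood this is the only slow component, however close $d$ is to $1/2$.

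*A parametric margin.* Let $Y_t$ be binomial with two trials and success probability $a$. The single width is
$$\omega(a)=-\Phi^{-1}(a^2)-\Phi^{-1}\{(1-a)^2\}.$$
It is analytic and diverges as $a\to0$, so its derivative vanishes only at isolated points. At all other points, Theorem 3(c) shows that the mean $EY_t=2a$ is estimated at rate $\sqrt n$. The sample mean has only the rate $n^{1/2-d}$.

## 4 Discussion

Our results give a first-order theory for exact likelihood inference on ordinal series with a long memory Gaussian copula. They show that the transition at $d=1/4$ belongs to particular estimators, and not to the statistical model. The tool behind them, Equation (4), combines the curvature from the observations with the degenerate precision of the latent series. Neither is enough alone.

The results have three limits. First, they concern the exact likelihood, so any simulation error in its evaluation must be controlled separately. Second, $\mathcal I$ is characterized variationally rather than in closed form. Last, we do not treat unbounded counts or antipersistent series. In the latter case the spectral density vanishes at zero, and the augmentation in Section 3.1 is unavailable.

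## Appendix A: Proof of Theorem 1

In this appendix $d=d_0$, and $\|\cdot\|_p$ is the $L^p$ norm under $\psi_0$.

**Step 1: Reduction to $s\in\mathcal W$.** The $s_t$ are conditionally independent and centered given $\xi$, so $\|R_n\|_2\le\|s\|_2$. Any $s$ in the theorem is an $L^2$ limit of functions of $(\xi,Y_0)$ that lie in $\mathcal W$. Subtracting their conditional means given $\xi$ keeps them in $\mathcal W$ and does not increase the approximation error. Since $R_n$ is linear in $s$, both the convergence of $ER_n^2$ and part (b) pass to such limits.

We therefore assume $s\in\mathcal W$. We drop from $S_n$ the $O(1)$ terms that involve coordinates outside $\{1,\dots,n\}$. Write $v_n=ER_n^2$, and let $v$ be the supremum in Equation (4).

**Step 2: The finite-dimensional formula.** Given $\mathbf Y$, the vector $(\xi_1,\dots,\xi_n)$ has a density $e^{-U}$ with
$$\nabla^2U=\Sigma_n^{-1}+\operatorname{diag}(\kappa_1,\dots,\kappa_n).$$
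Consider vector fields $u=(u(1),\dots,u(n))$ whose components lie in $\mathcal W$ and depend only on coordinates $1,\dots,n$. Set
$$\delta(u)=u'\nabla U-\operatorname{div}u,\qquad \mathcal E_n(u)=E|\nabla u|^2+E\sum_t\kappa_tu(t)^2+E\,u'\Sigma_n^{-1}u,$$
where $|\cdot|$ is the Euclidean norm of an array. Integration by parts gives, for smooth $F$ that is bounded with bounded gradient,
$$E\{F\delta(u)\mid\mathbf Y\}=E(u'\nabla F\mid\mathbf Y).\tag{5}$$
A second integration by parts gives
$$E\delta(u)^2=E\Big\{\sum_{i,j}\partial_iu(j)\,\partial_ju(i)+u'\nabla^2U\,u\Big\}\le\mathcal E_n(u),\tag{6}$$
with equality for gradient fields.

For a smooth positive log-concave density $e^{-U}$ on $\mathbb R^n$, the functions $\delta(\nabla F)$ with $F\in C_c^\infty$ are dense among the mean-zero functions in $L^2(e^{-U})$ (Cordero-Erausquelin, Fradelizi and Maurey, 2004). Applying this for each of the finitely many values of $\mathbf Y$ yields
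$$nv_n=\sup_u\{2E(u'\nabla S_n)-\mathcal E_n(u)\}.\tag{7}$$

**Step 3: The lower bound.** Fix $w\in\mathcal W$. Let $W(t)=w_t$ when $w_t$ depends only on coordinates $1,\dots,n$, and $W(t)=0$ otherwise. Away from the endpoints, $\partial_tS_n=(Ds)_t$. The ergodic theorem therefore gives
$$n^{-1}W'\nabla S_n\to E(w\,Ds)\quad\text{in }L^1.\tag{8}$$

For a finite sequence $x$, write $\hat x(\lambda)=\sum_tx_te^{it\lambda}$. Parseval's identity and the Cauchy–Schwarz inequality give
$$(x_1,\dots,x_n)\,\Sigma_n^{-1}(x_1,\dots,x_n)'\le\frac1{2\pi}\int|\hat x|^2\tilde f^{-1}d\lambda,\tag{9}$$
whatever the values of $x$ outside $\{1,\dots,n\}$. As $\tilde f^{-1}$ is continuous, Equation (9) and Fejér's theorem show that $\limsup n^{-1}\mathcal E_n(W)\le\mathcal E(w)$. By Equations (5), (6) and (8),
$$0\le\|R_n-n^{-1/2}\delta(W)\|_2^2\le v_n-2E(w\,Ds)+\mathcal E(w)+o(1).\tag{10}$$
Hence $v\le\liminf v_n\le\|s\|_2^2$.

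**Step 4: Two facts about stationary sequences.** Suppose that $w_1-w_0\in L^2$, although $w$ itself need not be. Let $\nu_w$ be the uncentered spectral measure of the increments $w_{t+1}-w_t$, and define
$$\mathcal A(w)=\int b\,d\nu_w,\qquad b(\lambda)=\{|1-e^{i\lambda}|^2\tilde f(\lambda)\}^{-1},\quad b(0)=\infty .$$
For $w\in L^2$ we have $\mathcal A(w)=\int\tilde f^{-1}d\rho_w\le C\|w\|_2^2$.

For each $M>0$, the function $\min(b,M)^{1/2}$ is positive, even and continuous. It can thus be approximated uniformly from below by real even trigonometric polynomials. Multiplying these by $e^{i\lambda}-1$ and letting $M\to\infty$ gives
$$\mathcal A(w)=\sup_q\Big\|\sum_jq_jw_j\Big\|_2^2,\tag{11}$$
where the supremum is over finite real sequences $q$ with $|\hat q|^2\tilde f\le1$. Every such $q$ sums to zero. In particular, $\mathcal A^{1/2}$ is a seminorm.

Since $\sum_{j\ge1}j^{-1-2d}|1-e^{ij\lambda}|^2\asymp|\lambda|^{2d}$, we also have
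$$\mathcal A(w)\asymp\sum_{j\ge1}j^{-1-2d}E(w_j-w_0)^2 .$$
Put $\chi_M(x)=M\tanh(x/M)$. The map $x\mapsto x-\chi_M(x)$ is 1-Lipschitz and tends to zero pointwise. Dominated convergence gives our first fact:
$$\mathcal A(w)<\infty\quad\Longrightarrow\quad\mathcal A(w-\chi_M(w))\to0\ \text{ as }M\to\infty.\tag{12}$$

The second fact is that
$$\|w\|_{3/2}\le C\big(\|w_1-w_0\|_2+\|\kappa_0^{1/2}w\|_2\big).\tag{13}$$
To prove it, let $N=\min\{j\ge0:\xi_j^2\le2\}$. The Euclidean norm of $(\xi_0,\dots,\xi_{j-1})$ has mean at most $\sqrt j$, and $\|\Sigma_j\|_{\rm op}\le Cj^{2d}$ by (A3). Gaussian concentration gives $P(N\ge j)\le\exp(-cj^{1-2d})$. Since $\kappa_N$ is bounded below by a positive constant,
$$|w_0|\le C\sum_{j\ge0}1\{N\ge j\}\big(|w_{j+1}-w_j|+\kappa_j^{1/2}|w_j|\big).$$
Equation (13) follows from Hölder's inequality, because $\sum_jP(N\ge j)^{1/6}<\infty$.

**Step 5: The upper bound.** Choose $u^n$ within one of the supremum in Equation (7). By Equations (5) and (6),
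$$E(u^{n\prime}\nabla S_n)\le\{nv_n\mathcal E_n(u^n)\}^{1/2},$$
so $\mathcal E_n(u^n)=O(n)$. Also $u^n(t)^2\le u^{n\prime}\Sigma_n^{-1}u^n$, and thus $\|u^n(t)\|_2=O(\sqrt n)$ uniformly in $t$.

Pass to a subsequence along which $v_n\to\bar v=\limsup v_n$ and the three terms of $n^{-1}\mathcal E_n(u^n)$ converge, say to $e_1,e_2,e_3$. Average the translated components:
$$w^n=\frac1n\sum_{t=1}^n\{u^n(t)\}_{-t}\in\mathcal W .$$
The endpoint terms are negligible, so $E(w^nDs)=n^{-1}E(u^{n\prime}\nabla S_n)+O(n^{-1/2})$. It follows that
$$2E(w^nDs)\to\bar v+e_1+e_2+e_3.\tag{14}$$
Jensen's inequality and stationarity give
$$\limsup\sum_jE(\partial_jw^n)^2\le e_1,\qquad\limsup E\{\kappa_0(w^n)^2\}\le e_2.\tag{15}$$

Next fix $q$ as in Equation (11), and set $u^n(t)=0$ outside $\{1,\dots,n\}$. Then
$$\sum_jq_jw_j^n=\frac1n\sum_r\Big\{\sum_jq_ju^n(r+j)\Big\}_{-r}.$$
Let $Q$ be the matrix of those filters $u\mapsto\sum_jq_ju(r+j)$ whose indices all lie in $\{1,\dots,n\}$. It has at most $n$ rows. The matrix $Q\Sigma_nQ'$ is Toeplitz with symbol at most one, so $Q\Sigma_nQ'\le I$ and hence $Q'Q\le\Sigma_n^{-1}$. The remaining $O(1)$ values of $r$ contribute $O(n^{-1/2})$ in $L^2$. By Jensen's inequality,
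$$\limsup\Big\|\sum_jq_jw_j^n\Big\|_2^2\le e_3.\tag{16}$$

Taking $\hat q$ to be a small multiple of $e^{i\lambda}-1$ shows that $w_1^n-w_0^n$ is bounded in $L^2$. By Equations (13) and (15), the tuples
$$\big(w^n,\ (\partial_jw^n)_j,\ \kappa_0^{1/2}w^n,\ w_1^n-w_0^n\big)$$
are then bounded in the reflexive space $L^{3/2}\times L^2(\ell^2)\times L^2\times L^2$.

By Mazur's lemma, there are convex combinations $\tilde w^k\in\mathcal W$ of the $w^n$ with $n\ge k$ whose tuples converge strongly. Let $w$ be the $L^{3/2}$ limit of $\tilde w^k$. Equations (14)–(16) are preserved by such convex combinations. Since $Ds$ is bounded, they give, together with Equation (11),
$$2E(w\,Ds)=\bar v+e_1+e_2+e_3,\qquad E(\kappa_0w^2)\le e_2,\qquad\mathcal A(w)\le e_3 .$$

For fixed $M$, the functions $\chi_M(\tilde w^k)$ lie in $\mathcal W$ and converge to $\chi_M(w)$ in $L^2$. Also $|\chi_M'|\le1$ and $|\chi_M(x)|\le|x|$. Using these functions in the definition of $v$ gives
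$$v\ge2E\{\chi_M(w)Ds\}-e_1-e_2-\mathcal A(\chi_M(w)).$$
Letting $M\to\infty$ and applying Equation (12) gives $v\ge\bar v$. With Step 3, this proves part (a).

**Step 6: Conditional normality.** Choose $w\in\mathcal W$ within $\varepsilon^2$ of the supremum in Equation (4), and define $W$ as in Step 3. Equation (10) gives
$$\limsup\|R_n-n^{-1/2}\delta(W)\|_2\le\varepsilon .$$
Taking the inner product with $R_n$, and using Equations (5) and (8), gives $|E(w\,Ds)-v|\le\varepsilon\sqrt v$.

Let $\varphi_n(x)=E(e^{ixR_n}\mid\mathbf Y)$. Equation (5) with $F=e^{ixR_n}$ yields
$$|\varphi_n'(x)+vx\varphi_n(x)|\le E\big(|R_n-n^{-1/2}\delta(W)|\,\big|\,\mathbf Y\big)+|x|\,E\big(|n^{-1}W'\nabla S_n-v|\,\big|\,\mathbf Y\big).$$
Solving this differential inequality with $\varphi_n(0)=1$, and using Equation (8), gives
$$\limsup E|\varphi_n(x)-e^{-vx^2/2}|\le\varepsilon(|x|+x^2\sqrt v).$$
As $\varepsilon$ is arbitrary, part (b) follows. ∎

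## Appendix B: Proof of Theorem 2

**Step 1: The latent score for the level is asymptotically observed.** Let
$$\tilde r_n^2=\mathbf 1'\Sigma_n^{-1}\mathbf 1,\qquad\Lambda_n=\mathbf 1'\Sigma_n^{-1}(\xi_1,\dots,\xi_n)'/r_n .$$
Equation (1) applies to both $f$ and $\tilde f$ with the same $g(0)$, so $\tilde r_n/r_n\to1$.

The vectors $a=\Gamma_n^{-1}\mathbf 1/r_n^2$ and $\tilde a=\Sigma_n^{-1}\mathbf 1/\tilde r_n^2$ both sum to one. Therefore
$$(a-\tilde a)'\Sigma_n(a-\tilde a)+\sigma^2|a|^2=r_n^{-2}-\tilde r_n^{-2}=o(r_n^{-2}).$$
Since $\alpha=r_na$, we obtain $|\alpha|\to0$ and $\|\Lambda_n-\sum_t\alpha_tX_t\|_2\to0$. Note also that $\alpha'\Gamma_n\alpha=1$.

Now consider
$$\eta_t=\frac{1\{Y_t\ge1\}-\Phi(\mu_0)}{\phi(\mu_0)}-X_t .$$
Its Hermite expansion in $X_t$ has no terms of degree zero or one. Its autocovariance is therefore $\sum_{j\ge2}b_j\gamma(k)^j$ for summable $b_j\ge0$.

Choose $\tau\in(\max(0,4d_0-1),\,2d_0)$. The convolution of $|\lambda|^{-2d_0}$ with itself on the circle is $O(|\lambda|^{-\tau})$. By induction, the spectral density of $\gamma^j$ is $O(|\lambda|^{-\tau})$ for each $j\ge2$. For all large $j$, these densities are uniformly bounded by (A3). Thus, for any $\varepsilon>0$, the spectral density of $\eta$ is at most $\varepsilon f+C_\varepsilon$, and
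$$\operatorname{Var}\Big(\sum_t\alpha_t\eta_t\Big)\le\varepsilon+C_\varepsilon|\alpha|^2 .$$
We conclude that
$$\|\Lambda_n-\Delta_{n0}\|_2\to0.\tag{17}$$

**Step 2: The augmented likelihood ratio.** Fix $h$, and write $(\beta_n,\omega_n)=\theta_0+h_1/\sqrt n$. Let $A_\beta:\ell^2\to\mathbb R^n$ be the linear filter that defines $(\xi_1(\beta),\dots,\xi_n(\beta))$, and set
$$m_n=A_{\beta_0}'\Sigma_n^{-1}\mathbf 1/r_n .$$
Then $A_{\beta_0}m_n=\mathbf 1/r_n$, $|m_n|\to1$ and $\langle m_n,z\rangle=\Lambda_n$.

Put $e=h_0(A_{\beta_0}-A_{\beta_n})m_n$. By (A2), the matrix $(A_{\beta_0}-A_{\beta_n})(A_{\beta_0}-A_{\beta_n})'$ is Toeplitz with symbol at most $F/n$, where
$$F(\lambda)=C|\lambda|^{-2\bar d}(1+\log^2|\lambda|)$$
is integrable. Its operator norm is at most $M/n+\int_{\{F>M\}}F$ for every $M$. Hence $|e|\to0$.

Define an alternative law for $(z,\mathbf Y)$ as follows. Shift $z$ by $h_0m_n$. Given $z$, draw the $Y_t$ independently from $p(\cdot\mid\mu_0+\xi_t(\beta_n)+e_t,\omega_n)$. The resulting law of $\mathbf Y$ is exactly that of the local parameter $h$. Therefore $Z_n(h)=E(Z_n^c\mid\mathbf Y)$, where
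$$\log Z_n^c=h_0\Lambda_n-\tfrac12h_0^2|m_n|^2+\sum_{t=1}^n\log\frac{p(Y_t\mid\mu_0+\xi_t(\beta_n)+e_t,\omega_n)}{p(Y_t\mid\mu_0+\xi_t,\omega_0)}.$$

We expand the last sum in the increments $\zeta_t=(\xi_t(\beta_n)-\xi_t+e_t,\ \omega_n-\omega_0)$. These are Gaussian, with $\sum_t\|\zeta_t\|_2^2=O(1)$ and $\max_t\|\zeta_t\|_2\to0$. By the polynomial bounds on the derivatives of $\log p$, the third-order remainder is $O(\sum_t\|\zeta_t\|_2^3)=o(1)$ in $L^1$.

Moreover, $\zeta_t$ differs from $n^{-1/2}$ times the derivative of $(\xi_t(\beta),\omega)$ in direction $h_1$ by a Gaussian remainder. The squared $L^2$ norms of these remainders sum to $o(1)$. They may be dropped from the linear term, because its summands are conditionally independent and centered. They may be dropped from the quadratic term by the Cauchy–Schwarz inequality.

Write $s=h_1's^*$. The ergodic theorem and the information identity for $p$ now give
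$$\log Z_n^c=h_0\Lambda_n+n^{-1/2}S_n-\tfrac12(h_0^2+Es^2)+o_p(1).\tag{18}$$
Given $z$, Lyapunov's theorem and the ergodic theorem give $n^{-1/2}S_n\Rightarrow N(0,Es^2)$ almost surely. Since $\Lambda_n$ is a function of $z$,
$$h_0\Lambda_n+n^{-1/2}S_n\Rightarrow N(0,h_0^2+Es^2).\tag{19}$$
Thus $Z_n^c$ has mean one and converges in law to a variable with mean one. It is therefore uniformly integrable.

**Step 3: Integrating out the latent variables.** By Equations (3) and (17), the left side of Equation (19) is $h'\Delta_n+R_n+o_p(1)$. Theorem 1(b) factorizes its characteristic function, which gives
$$h'\Delta_n\Rightarrow N(0,h_0^2+Es^2-v(s))=N(0,h'\mathcal Jh).$$

Put $B_n=h'\Delta_n-\frac12(h_0^2+Es^2)$, which is tight and a function of $\mathbf Y$. By Theorem 1(b), the conditional law of $R_n$ converges weakly in probability to $N(0,v(s))$. Together with Equation (18), this gives, for each $M$,
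$$E\{\min(Z_n^c,M)\mid\mathbf Y\}=\int\min\big(e^{B_n+x\sqrt{v(s)}},M\big)\phi(x)\,dx+o_p(1).$$
Uniform integrability and tightness let us send $M\to\infty$. We obtain $Z_n(h)=e^{B_n+v(s)/2}+o_p(1)$, which is the stated expansion. ∎

## Appendix C: Proof of Theorem 3

We must control $Z_n(h)$ for large $|h|$. We do so with tests based on statistics that are insensitive to slow drifts in the level.

Set $\rho=(1/2-\bar d)/2$, and fix an integer $J\ge1/\rho$. Then $\sum_k|\gamma_\beta(k)|^J\le C$ by (A3). For a function $\ell$ of $(Y_0,\dots,Y_m)$, define
$$T_\ell=\frac1{n-m}\sum_{t=1}^{n-m}\ell_t,\qquad M_\ell(\psi)=E_\psi\ell,\qquad\varepsilon_\ell(\psi)=\max_{1\le j<J}|\partial_\mu^jM_\ell(\psi)| .$$
The function $M_\ell$ depends smoothly on $\mu$, $\omega$ and finitely many autocorrelations. Hence it and all its $\mu$-derivatives are continuously differentiable on $\Psi$.

**Lemma 1.** *For $p\ge2$ and $n>2m$, uniformly in $\psi$,*
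$$\|T_\ell-M_\ell(\psi)\|_{L^p(P_\psi)}\le C_{p,\ell}\big\{n^{-1/2}+\varepsilon_\ell(\psi)\,n^{d(\beta)-1/2}\big\}.$$

**Proof**: Given $\xi$, the summands are bounded and $m$-dependent, so $\|T_\ell-E(T_\ell\mid\xi)\|_p\le Cn^{-1/2}$. Next,
$$F=(n-m)E(T_\ell\mid\xi)=\sum_t\bar\ell(\xi_t,\dots,\xi_{t+m}),$$
where the derivatives of $\bar\ell$ of each order are bounded uniformly in $\psi$.

Regard $F$ as a function of independent standard normal variables. The Gaussian Poincaré inequality $\|F-EF\|_p\le C_p\|\,|\nabla F|\,\|_p$ holds with a dimension-free constant, including for functions with values in a Euclidean space (Pisier, 1986). Iterating it, as in Adamczak and Wolff (2015), gives
$$\|F-EF\|_p\le C\Big(\sum_{j=1}^{J-1}|E\nabla^jF|+\big\|\,|\nabla^JF|\,\big\|_p\Big).$$

Let $\tilde\gamma$ be the autocovariance of $\xi$. The chain rule and Hölder's inequality give the pointwise bound
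$$|\nabla^JF|^2\le Cn\sum_k|\tilde\gamma(k)|^J\le Cn .$$
For $j<J$ and $a\in\{0,\dots,m\}^j$, put $b_a=E\,\partial_{a_1}\cdots\partial_{a_j}\bar\ell$. Then $\sum_ab_a=\partial_\mu^jM_\ell(\psi)$, and
$$|E\nabla^jF|^2=\sum_{s,t}\sum_{a,a'}b_ab_{a'}\prod_{i=1}^j\tilde\gamma(s-t+a_i-a_i').$$
By the bounded variation in (A3), replacing each product by $\tilde\gamma(s-t)^j$ changes the sum by $O(n)$. What remains is at most $C\varepsilon_\ell(\psi)^2n^{1+2d(\beta)}$. ∎

**Lemma 2.** *There is a vector $\ell^*$ of functions of finitely many observations such that*
$$\nabla_\theta M_{\ell^*}(\psi_0)=I,\qquad\partial_\mu^jM_{\ell^*}(\psi_0)=0\quad(1\le j\le2J).$$

**Proof**: It suffices to show that these derivatives are linearly independent as functionals of a scalar $\ell$. Suppose that
$$\Big(\sum_{j=1}^qb_j\partial_\mu^j+a'\nabla_\theta\Big)M_\ell(\psi_0)=0\quad\text{for every }\ell .$$
If $q\ge2$, take $\ell=\prod_{i=1}^q[1\{Y_{iN}\ge1\}-\Phi(\mu_0)]$ and let $N\to\infty$. Both $\gamma_\beta(k)$ and $\nabla_\beta\gamma_\beta(k)$ tend to zero as $k\to\infty$, by the Riemann–Lebesgue lemma. The derivatives in question therefore converge to those of $\{\Phi(\mu)-\Phi(\mu_0)\}^q$. This gives $b_q\,q!\,\phi(\mu_0)^q=0$. By downward induction, $b_j=0$ for all $j\ge2$.

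Taking $\ell=1\{Y_0\ge1\}$ now gives $b_1=0$. Taking $\ell=1\{Y_0\ge k\}$ for $k\ge2$ shows that the $\omega$-part of $a$ vanishes.

Finally take $\ell=1\{Y_0\ge1,Y_k\ge1\}$. The derivative of a bivariate normal orthant probability in its correlation is the density at the corner, which is positive (Plackett, 1954). So the $\beta$-part of $a$ is orthogonal to $\nabla_\beta\gamma_{\beta_0}(k)$ for all $k\ge1$. The same holds at $k=0$, because the variance is fixed. By (A4), $a=0$. ∎

**Lemma 3.** *For every $N$ there is $C_N$ such that $EZ_n(h)^{1/2}\le C_N(1+|h|)^{-N}$ for all large $n$ and all admissible $h$.*

**Proof**: Let $\psi$ correspond to $h$. We may assume $4\le|h|\le C\sqrt n$.

It suffices to find a statistic whose means under $\psi_0$ and $\psi$ are a distance $B>0$ apart, and whose centered $L^p$ norms under both laws are at most $C_pB|h|^{-c}$ for all $p$, with $c>0$ fixed. Indeed, let $A$ be the event that the statistic is within $B/2$ of its mean under $\psi_0$. The Cauchy–Schwarz and Markov inequalities then give
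$$EZ_n(h)^{1/2}\le P_{\psi_0}(A^c)^{1/2}+P_\psi(A)^{1/2}\le C_p|h|^{-cp/2}.$$

Write $\delta_0=|\mu-\mu_0|$ and $\delta_1=|\theta-\theta_0|$, and fix a small $\eta>0$. In each of four exhaustive cases we bound the ratio of the centered $L^p$ norms to $B$.

*Case 1: $\delta_0\ge n^{-\rho}$.* Use $\ell=1\{Y_0\ge1\}$, for which $B\ge c\delta_0$. By Lemma 1 the ratio is $O(n^{-\rho})$.

*Case 2: $\delta_0<n^{-\rho}$ and $\delta_1\ge\eta$.* By (A4), the univariate and bivariate probabilities used in Lemma 2 identify $\psi$. By compactness, one of a fixed finite set of them has $B\ge c$. The ratio is $O(n^{-2\rho})$.

*Case 3: $\delta_0<n^{-\rho}$ and $n^{-1/2}|h|^{1/2}\le\delta_1<\eta$.* Use $\ell^*$. Taylor expansion in $\mu$ and Lemma 2 give
$$|M_{\ell^*}(\mu,\theta_0)-M_{\ell^*}(\psi_0)|+\varepsilon_{\ell^*}(\mu,\theta_0)\le C\delta_0^J\le C/n .$$
For small $\eta$ and large $n$, it follows that $B\ge\delta_1/4$ and $\varepsilon_{\ell^*}(\psi)\le C\delta_1$. Also $\varepsilon_{\ell^*}(\psi_0)=0$. The ratio is $O(|h|^{-1/2}+n^{-2\rho})$.

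*Case 4: $\delta_1<n^{-1/2}|h|^{1/2}$.* Here $\delta_1\le Cn^{-1/4}$, so $n^{d(\beta)}\le Cn^{d_0}$. Also $r_n\delta_0\ge|h|/2$. Use $\ell=1\{Y_0\ge1\}$ again. By Equation (1) the ratio is $O(|h|^{-1})$.

Since $|h|\le C\sqrt n$, every ratio is $O(|h|^{-c})$ for some fixed $c>0$. ∎

**Positive information.** The variables $Z_n(h)^{1/2}$ are bounded in $L^2$. Theorem 2 therefore gives $EZ_n(h)^{1/2}\to\exp(-h'\mathcal Jh/8)$. By Lemma 3 this limit tends to zero as $|h|\to\infty$, so $\mathcal J$ is positive definite.

**Uniform control of the likelihood.** Fix an integer $m>\max(2,\dim\psi)$. Equation (3) holds at every $\psi$. Jensen's inequality and the conditional Marcinkiewicz–Zygmund inequality then give
$$\|\nabla_\theta\log L_n(\psi)\|_{L^m(P_\psi)}\le C\sqrt n .$$

The score for $\mu$ is the conditional expectation, given $\mathbf Y$, of a centered normal variable with variance $\mathbf 1'\Sigma_n(\beta)^{-1}\mathbf 1$. To bound this variance, apply Equation (9) at $\beta$. Take $x$ equal to one on $\{1,\dots,n\}$ and decreasing linearly to zero over $n$ steps on each side. Hölder's inequality gives
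$$\mathbf 1'\Sigma_n(\beta)^{-1}\mathbf 1\le C\Big(\sum_tx_t^2\Big)^{1-d(\beta)}\Big(\sum_t(x_{t+1}-x_t)^2\Big)^{d(\beta)}\le Cn^{1-2d(\beta)} .$$
After division by $r_n^2$, this is $O(1)$ if $|\theta-\theta_0|\le n^{-1/4}$, and $O(n)=O(|h|^4)$ otherwise. Consequently $\zeta_n=Z_n^{1/m}$ satisfies
$$E\zeta_n(h)^m=1,\qquad E|\nabla\zeta_n(h)|^m=m^{-m}E_\psi|\nabla_h\log L_n|^m\le C(1+|h|)^{2m}.\tag{20}$$

For large $n$, partition the admissible rectangle of values of $h$ into boxes $Q$ with sides in $[1,2]$. The Gagliardo–Nirenberg inequality gives, for some $\tau\in(0,1)$,
$$\sup_Q\zeta_n\le C\|\zeta_n\|_{W^{1,m}(Q)}^{1-\tau}\|\zeta_n\|_{L^1(Q)}^{\tau}.$$
Also $E\zeta_n\le(EZ_n^{1/2})^{2/m}$. By Hölder's inequality, Equation (20) and Lemma 3, $E\sup_Q\zeta_n$ decays faster than any power of the distance from $Q$ to the origin. Summing over the boxes gives, for every $N$ and all $M\ge1$,
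$$E\sup_{|h|\ge M}\{|h|^NZ_n(h)\}^{1/m}\le C_N/M.\tag{21}$$
Equation (20) and Morrey's inequality also make $\zeta_n$ stochastically equicontinuous on compact sets. Hence the expansion in Theorem 2 holds uniformly on compact sets.

**Conclusion.** As $Z_n(\hat h)\ge1$, Equation (21) shows that $\hat h$ is tight. The uniform quadratic expansion, with $\mathcal J$ positive definite, then gives part (a).

Taking $N>\dim\psi$ in Equation (21), and setting $Z_n=0$ outside its domain, we obtain
$$\int\big|Z_n(h)-\exp(h'\Delta_n-\tfrac12h'\mathcal Jh)\big|\,dh\to0$$
in probability. The rescaled prior density is bounded and converges uniformly on compact sets to a positive constant. Multiplying by it and normalizing gives part (b).

In part (c), the likelihood ratio at $\psi(\hat\vartheta)$ is again at least one, so its local parameter is tight. Injectivity and compactness give $\hat\vartheta\to\vartheta_0$ in probability. The rank condition then makes $\sqrt n(\hat\vartheta-\vartheta_0)$ tight.

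Because $r_n=o(\sqrt n)$, the point $\vartheta_0+x/\sqrt n$ has local parameter $(0,Gx)+o(1)$, uniformly for bounded $x$. Its log likelihood ratio is therefore
$$x'G'\Delta_{n1}-\tfrac12x'G'\mathcal IGx+o_p(1),$$
uniformly on compact sets. Maximizing over $x$ proves part (c). ∎

## References

Adamczak, R. and Wolff, P. (2015). Concentration inequalities for non-Lipschitz functions with bounded derivatives of higher order. *Probability Theory and Related Fields*, 162.

Adenstedt, R. K. (1974). On large-sample estimation for the mean of a stationary random sequence. *Annals of Statistics*, 2.

Arcones, M. A. (1994). Limit theorems for nonlinear functionals of a stationary Gaussian sequence of vectors. *Annals of Probability*, 22.

Betken, A., Buchsteiner, J., Dehling, H., Münker, I., Schnurr, A. and Woerner, J. H. C. (2021). Ordinal patterns in long-range dependent time series. *Scandinavian Journal of Statistics*, 48.

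Bickel, P. J., Ritov, Y. and Rydén, T. (1998). Asymptotic normality of the maximum-likelihood estimator for general hidden Markov models. *Annals of Statistics*, 26.

Cohen, S., Gamboa, F., Lacaux, C. and Loubes, J.-M. (2013). LAN property for some fractional type Brownian motion. *ALEA*, 10.

Cordero-Erausquelin, D., Fradelizi, M. and Maurey, B. (2004). The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems. *Journal of Functional Analysis*, 214.

Dahlhaus, R. (1989). Efficient parameter estimation for self-similar processes. *Annals of Statistics*, 17.

Dehling, H. and Taqqu, M. S. (1989). The empirical process of some long-range dependent sequences with an application to U-statistics. *Annals of Statistics*, 17.

Dobrushin, R. L. and Major, P. (1979). Non-central limit theorems for non-linear functionals of Gaussian fields. *Zeitschrift für Wahrscheinlichkeitstheorie und verwandte Gebiete*, 50.

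Giraitis, L. and Taqqu, M. S. (1999). Whittle estimator for finite-variance non-Gaussian time series with long memory. *Annals of Statistics*, 27.

Helffer, B. and Sjöstrand, J. (1994). On the correlation for Kac-like models in the convex case. *Journal of Statistical Physics*, 74.

Ibragimov, I. A. and Has'minskii, R. Z. (1981). *Statistical Estimation: Asymptotic Theory*. Springer.

Jensen, J. L. and Petersen, N. V. (1999). Asymptotic normality of the maximum likelihood estimator in state space models. *Annals of Statistics*, 27.

Jia, Y., Kechagias, S., Livsey, J., Lund, R. and Pipiras, V. (2023). Latent Gaussian count time series. *Journal of the American Statistical Association*, 118.

Kedem, B. (1980). *Binary Time Series*. Marcel Dekker.

Le Cam, L. and Yang, G. L. (1988). On the preservation of local asymptotic normality under information loss. *Annals of Statistics*, 16.

Livsey, J., Lund, R., Kechagias, S. and Pipiras, V. (2018). Multivariate integer-valued time series with flexible autocovariances and their application to major hurricane counts. *Annals of Applied Statistics*, 12.

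Louis, T. A. (1982). Finding the observed information matrix when using the EM algorithm. *Journal of the Royal Statistical Society B*, 44.

Masarotto, G. and Varin, C. (2012). Gaussian copula marginal regression. *Electronic Journal of Statistics*, 6.

Naddaf, A. and Spencer, T. (1997). On homogenization and scaling limit of some gradient perturbations of a massless free field. *Communications in Mathematical Physics*, 183.

Pisier, G. (1986). Probabilistic methods in the geometry of Banach spaces. In *Probability and Analysis*, Lecture Notes in Mathematics 1206. Springer.

Pitt, M., Chan, D. and Kohn, R. (2006). Efficient Bayesian inference for Gaussian copula regression models. *Biometrika*, 93.

Plackett, R. L. (1954). A reduction formula for normal multivariate integrals. *Biometrika*, 41.

Sinn, M. and Keller, K. (2011). Estimation of ordinal pattern probabilities in Gaussian processes with stationary increments. *Computational Statistics and Data Analysis*, 55.

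Taqqu, M. S. (1979). Convergence of integrated processes of arbitrary Hermite rank. *Zeitschrift für Wahrscheinlichkeitstheorie und verwandte Gebiete*, 50.

van der Vaart, A. W. (1998). *Asymptotic Statistics*. Cambridge University Press.
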